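\documentclass[11pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\Si}{\Sigma}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\spt}{spt}

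\begin{document}
\title[Generic regularity modulo two in dimension nine]{On the generic regularity of area-minimizing hypersurfaces modulo two in dimension nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M^9$ be a closed manifold and let $\alpha\in H_8(M;\Z_2)$ be non-zero. For an open and dense set of smooth metrics on $M$, every area-minimizing cycle in $\alpha$ is a smooth embedded hypersurface. The manifold may be non-orientable and the minimizers may be one-sided. In particular, if $H_1(M;\Z_2)\neq 0$, then a generic metric on $M$ admits a smooth closed embedded minimal hypersurface, with no assumption on the curvature.
\end{abstract}

\maketitle

\section{Introduction}

An area-minimizing hypersurface in a Riemannian manifold $M^{n+1}$ is smooth outside a closed set of dimension at most $n-7$ \cite{fed}, and singularities do occur once $n+1\geq 8$ \cite{bdg}. It is an old question whether they disappear after a small change of the metric \cite[Problem 108]{yau}. For $n+1=8$ this was proved by Smale \cite{sma}, building on Hardt--Simon \cite{hs}. Chodosh--Mantoulidis--Schulze \cite{cms,cms2} treated dimensions $9$ and $10$, and together with Wang \cite{cmsw} they reached dimension $11$. These theorems concern classes in $H_n(M;\Z)$ of an oriented manifold.

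If $H_n(M;\Z)=0$, one can look for smooth minimal hypersurfaces by min-max. In dimension $8$ they exist for generic metrics, by Chodosh--Liokumovich--Spolaor \cite{cls} in positive Ricci curvature and by Li--Wang \cite{lw} in general. Very recently, Caniato--Gaudet--Sarnataro--Schulze--Talipov \cite{cgsst} obtained generic existence in dimensions $9$, $10$ and $11$, assuming positive Ricci curvature.

Minimizers with $\Z_2$ coefficients are not covered by the results in dimension $9$ and above. The method of \cite{cms,cmsw} pushes a minimizer to one side and shows that almost every member of the resulting nested family is smooth. A minimizer modulo two can be one-sided, as it always is in $\mathbb{RP}^{n+1}$. This causes no trouble near an isolated singular point. Starting in dimension $9$, however, the singular set might contain a loop along which the two sides are exchanged, and near such a loop there is no side to push to. In this paper we settle the problem in that dimension.

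\begin{thm}\label{t.main}
Let $M^9$ be a closed manifold and $0\neq\alpha\in H_8(M;\Z_2)$. The set of smooth metrics $g$ for which every $g$-area-minimizing cycle in $\alpha$ is a smooth embedded hypersurface is open and dense in the $C^\infty$ topology.
\end{thm}

\begin{cor}\label{c.main}
Let $M^9$ be a closed manifold with $H_1(M;\Z_2)\neq0$. Then an open and dense set of smooth metrics on $M$ admit a smooth closed embedded minimal hypersurface.
\end{cor}

Corollary \ref{c.main} is a consequence of Theorem \ref{t.main} and Poincar\'e duality. It applies, for instance, to $\mathbb{RP}^9$ and to the $9$-dimensional lens spaces of even order. For these manifolds $H_8(M;\Z)=0$, and to our knowledge the conclusion was known only in positive Ricci curvature.

The proof has two parts. In Section \ref{s.continua} we show that for a generic metric a minimizer is two-sided near its singular set, because that set is totally disconnected. As in \cite{lw,clw}, where isolated singularities are treated, the underlying principle is that a persistent singularity restricts the growth of Jacobi fields. We assume nothing about uniqueness, integrability, strict stability or strict minimality of tangent cones. In Section \ref{s.smoothing} we apply \cite{cmsw} to a nested family of Plateau solutions near the singular set, and arrange that one of the smooth solutions, once glued back, is a global minimizer. The reduction to a local Plateau problem follows \cite{cls,cgsst}, and affine lower bounds for the combined area also appear in \cite{cgsst}. The first part uses that the singular set is at most one-dimensional, so we leave dimensions $10$ and $11$ open.

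\subsection*{Statement on AI use}
The arguments and the text of this article were produced by an AI system.

\section{Minimizers modulo two}

We fix $M^9$ and $\alpha$ as in Theorem \ref{t.main}. Let $\cG$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. It is a metrizable Baire space, and we fix a distance on it. All chains are rectifiable chains modulo two, and $\bM$ denotes mass. A \emph{$g$-minimizer} is a cycle of least $g$-mass in $\alpha$; one exists by \cite{fle}. For $Z\subset M$, $x\in M$ and $s>0$ we write
\[Z^{x,s}=s^{-1}\exp_x^{-1}(Z)\subset T_xM\cong\R^9\]
for the rescaling of the part of $Z$ in a normal chart at $x$.

In a small ball, a minimizer is the boundary of a perimeter-minimizing set. The following facts are therefore standard; see \cite{sim,mag}.
\begin{itemize}
\item[(M1)] A minimizer has multiplicity one, and we identify it with its support $\Si$. Its area ratios are almost monotone in the radius. Its density $\Theta_\Si$ exceeds $1$ exactly on $\sing\Si$, which is a compact set of dimension at most $1$.
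\item[(M2)] If $g_j\to g$, every sequence of $g_j$-minimizers $\Si_j$ has a subsequence converging to a $g$-minimizer $\Si$. The convergence holds in the flat norm, as measures, in the Hausdorff distance, and smoothly near $\reg\Si$. If $x_j\to x$, then $\limsup\Theta_{\Si_j}(x_j)\leq\Theta_\Si(x)$. The same is true locally for rescalings $\Si_j^{x_j,s_j}$ with $s_j\to0$, the limit being a minimizing boundary in $\R^9$.
\end{itemize}

For a smooth function $\omega>0$ let $g_\omega=\omega^{1/4}g$. The $g_\omega$-area of a hypersurface $\Si$ is $\int_\Si\omega\,d\cH^8$.

\begin{lem}\label{l.unique}
Let $\Si$ be a $g$-minimizer, and let $\omega\geq1$ with $\{\omega=1\}=\Si$. Then $\Si$ is the only $g_\omega$-minimizer.
\end{lem}

\begin{proof}
A $g_\omega$-minimizer $\Si'$ satisfies $\cH^8(\Si)\leq\cH^8(\Si')\leq\int_{\Si'}\omega\leq\cH^8(\Si)$. Hence $\Si'\subset\Si$, and the two have the same area.
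\end{proof}

Such functions $\omega$ exist arbitrarily close to $1$, since every closed set is the zero set of a non-negative smooth function.

\subsection{Preliminaries on Jacobi fields}
For $\theta>1$, let $\sC_\theta$ be the set of minimizing cones in $\R^9$ of density $\theta$ which are rotations of a product $C_0\times\R$. The cone $C_0\subset\R^8$ has a smooth connected link, so $C\in\sC_\theta$ is singular exactly along its axis. The set $\sC_\theta$ is compact, and convergence in it implies smooth convergence of the links.

Let $y$ be the coordinate along the axis and $r$ the distance to it. The Jacobi operator of $C$ is
\[L_C=\partial_r^2+\tfrac6r\partial_r+\partial_y^2+r^{-2}(\Delta+|A|^2),\]
where $\Delta$ and $A$ refer to the link of $C_0$. Let $\lambda_1<\lambda_2\leq\dots$ be the eigenvalues of $-(\Delta+|A|^2)$, with orthonormal eigenfunctions $\psi_1>0,\psi_2,\dots$. Stability gives $\lambda_1\geq-25/4$, and Simons \cite{sms} proved $\lambda_1\leq-6$. Let $\gamma_k\geq-5/2$ be the solution of $\gamma_k(\gamma_k+5)=\lambda_k$. By compactness there is $\ve=\ve(\theta)\in(0,1/2]$ such that the continuous function $\gamma(C):=\gamma_1(C)+\ve$ satisfies
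\[\gamma_1(C)<\gamma(C)<\gamma_2(C),\qquad -\tfrac52<\gamma(C)\leq-\tfrac32\qquad\text{for all }C\in\sC_\theta.\]

\begin{lem}\label{l.liouville}
Let $C\in\sC_\theta$, and let $u$ be a smooth function on $\reg C$ such that $r^{-\gamma(C)}u$ is bounded. If $h=L_Cu$ has compact support in $\reg C$ and does not change sign, then $u=0$.
\end{lem}

\begin{proof}
Write $\gamma=\gamma(C)$, and let $u_k(r,y)$, $h_k(r,y)$ be the coefficients of $\psi_k$ in $u$ and $h$. Put $v=r^{-\gamma_1}u_1$ and $a=6+2\gamma_1\geq1$. Then $r^{-\ve}v$ is bounded and
\begin{equation}\label{e.v}
(r^av_r)_r+r^av_{yy}=r^{a-\gamma_1}h_1.
\end{equation}
Choose $r_0>0$ so that $h=0$ on $\{r\leq r_0\}$. Let $V$ be the convolution of $v$, in the variable $y$, with a Schwartz function whose Fourier transform is supported in $[-\Xi,\Xi]$. Put $m(r)=\sup_y|V(r,y)|$. Bernstein's inequality gives $|V_{yy}|\leq\Xi^2m(r)$. By \eqref{e.v}, $r^aV_r$ has a limit as $r\to0$. This limit is zero, since $V$ is bounded near the axis and $a\geq1$. Also $V\to0$ as $r\to0$. Integrating twice,
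\[m(r)\leq\Xi^2\,r\int_0^rm\qquad\text{for }r\leq r_0,\]
so $m=0$ on $(0,r_0]$. Letting the Schwartz function run through an approximate identity, we get $v=0$ on $\{r\leq r_0\}$. By analyticity, $v$ vanishes outside a rectangle containing $\spt h_1$. Integrating \eqref{e.v} now gives $\iint r^{a-\gamma_1}h_1=0$. Since $\psi_1>0$ and $h$ has one sign, $h=0$. By analyticity again, $u_1=0$.

Let $k\geq2$ and suppose that $\Lambda=\sup r^{-\gamma}|u_k|>0$. The equation for $u_k$ is invariant under dilations and under translations in $y$. Using these and a change of sign, and passing to a limit, we obtain a solution $\tilde u\leq\Lambda r^\gamma$ with equality at $(r,y)=(1,0)$. At that point the equation gives $\gamma(\gamma+5)-\lambda_k\geq0$. This contradicts $-5/2<\gamma<\gamma_k$.
\end{proof}

\section{Singular continua}\label{s.continua}

A \emph{continuum} is a non-empty compact connected set. The goal of this section is Proposition \ref{p.disconnected}. It rests on Lemmas \ref{l.blowup}--\ref{l.cross}, which are proved afterwards, in Section \ref{s.lemmas}.

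\begin{defn}\label{d.P}
A metric $g$ has \emph{property $(P)$} if the following holds. Let $\Si$ be a $g$-minimizer, let $\vartheta>1$ be rational, let $J\subset\{\Theta_\Si\geq\vartheta\}$ be a continuum, and let $\delta>0$. Then every metric in some neighborhood of $g$ has a minimizer $\Si'$ such that $\{\Theta_{\Si'}\geq\vartheta\}$ contains a continuum within Hausdorff distance $\delta$ of $J$.
\end{defn}

\begin{lem}\label{l.residual}
The metrics with property $(P)$ form a residual subset of $\cG$.
\end{lem}

\begin{proof}
The continua in $M$ form a compact metric space. Fix a countable family of closed balls in this space whose interiors form a basis. For such a ball $\mathscr B$ and a rational $\vartheta$, consider the set of metrics having a minimizer $\Si$ such that $\{\Theta_\Si\geq\vartheta\}$ contains a member of $\mathscr B$. This set is closed by (M2), so its boundary is nowhere dense. A metric lying on none of these countably many boundaries has property $(P)$.
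\end{proof}

\begin{pro}\label{p.disconnected}
If $g$ has property $(P)$, then the singular set of every $g$-minimizer is totally disconnected.
\end{pro}

For the rest of this section, $\Si$ is a $g$-minimizer and $J\subset\sing\Si$ is a continuum with more than one point. The function $\Theta_\Si|_J$ is upper semicontinuous, so it has a point of continuity $q$. We put $\theta=\Theta_\Si(q)>1$. Distances and rescalings refer to $g$.

\begin{lem}\label{l.blowup}
Let $x_j\in J$, $x_j\to q$ and $s_j\to0$.
\begin{enumerate}[(i)]
\item Along a subsequence, $\Si^{x_j,s_j}$ converges to some $C\in\sC_\theta$, and the sets $J^{x_j,s_j}$ accumulate only on the axis of $C$.
\item If $g_j\to g$ and $\Si_j\to\Si$ are $g_j$-minimizers, then every limit $S$ of $\Si_j^{x_j,s_j}$ has density at most $\theta$ at infinity.
\item A minimizing boundary in $\R^9$ with density at most $\theta$ at infinity which contains a non-empty open piece of $\reg C$ is equal to $C$.
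\end{enumerate}
\end{lem}

The limit $C$, and with it $\gamma(C)$, may depend on the sequence. We therefore replace the power $s^\gamma$ by a weight whose exponent varies slowly.

\begin{lem}\label{l.weight}
There is a function $w:J\times(0,1]\to[1,\infty)$ with $w(\cdot,1)=1$ such that the following hold.
\begin{enumerate}[(i)]
\item If $s\leq s'$, then $(s'/s)^{-5/2}\leq w(x,s')/w(x,s)\leq(s'/s)^{-3/2}$.
\item Let $\Si^{x_j,s_j}\to C$ as in Lemma \ref{l.blowup}, and let $x_j'\in J$ satisfy $\dist(x_j,x_j')=O(s_j)$. Then $w(x_j',\sigma s_j)/w(x_j,s_j)\to\sigma^{\gamma(C)}$ for every $\sigma>0$.
\end{enumerate}
\end{lem}

We call $z\in\Si$ \emph{$s$-regular} if $\Si\cap B_s(z)$ is a smooth graph over $T_z\Si$ with $|A|\leq1/s$.

\begin{lem}\label{l.spring}
There are constants $c,K>0$ and a smooth function $f\geq0$ with zero set $\Si$ such that, for all small $s$,
\[f\geq\exp(-Ks^{-1/4})\dist(\cdot,\Si)^2\]
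on the $cs$-neighborhood of the set of $s$-regular points.
\end{lem}

A compact set $Z$ is \emph{flat at $(x,R)$} if $Z^{x,R}\cap\overline B_1$ lies within distance $1/100$ of a line through $0$. It \emph{crosses at $(x,R)$} if $Z^{x,R}\cap\overline B_1$ contains a continuum of diameter at least $3/2$.

\begin{lem}\label{l.cross}
If $Z$ is flat and crosses at $(x,R)$, then it crosses at $(x,R/4)$.
\end{lem}

We shall use the following consequence of the cut wire theorem \cite[Theorem 5.2]{nad}.
\begin{itemize}
\item[$(*)$] If a continuous function on a continuum takes the values $a<b$, then some subcontinuum is mapped onto $[a,b]$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{p.disconnected}]
Suppose that $g$ has property $(P)$ and that $\Si$ and $J$ are as above. We derive a contradiction. Throughout, $j$ is large, and $K$ denotes constants that do not depend on $j$ or on the parameters chosen in Step 3.

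\smallskip\noindent\textbf{Step 1: A piece of $J$ without ends.}
By $(*)$ there is a continuum $J_j\subset J\cap\overline B_{8/j}(q)$ joining $q$ to $\partial B_{8/j}(q)$. By Lemma \ref{l.blowup}(i), it lies within $o(1/j)$ of a line through $q$. Orient this line so that the projection of $J_j$ covers $[0,7/j]$, and choose $q_j\in J_j$ projecting to $4/j$. Put
\[R_j=j^{-2},\qquad Q_j=\big(J\cap\overline B_{R_j}(q_j)\big)\times(0,R_j].\]
Let $x\in J\cap\overline B_{R_j}(q_j)$. By $(*)$ and Lemma \ref{l.blowup}(i), we have:
\begin{itemize}
\item[(a)] Every continuum within Hausdorff distance $R_j/j$ of $J_j$ crosses at $(x,1/j)$, and is flat at $(x,R)$ for $R_j\leq R\leq1/j$.
\end{itemize}
The set $J$ itself is flat at $(x,R)$ for all $R\leq1/j$. By Lemma \ref{l.cross} it crosses at $(x,4^{-k}/j)$ for every $k\geq0$. Consequently:
\begin{itemize}
\item[(b)] If $(x_j,s_j)\in Q_j$ and $\Si^{x_j,s_j}\to C$, then $J^{x_j,s_j}$ converges to the whole axis of $C$.
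\end{itemize}

\smallskip\noindent\textbf{Step 2: The distance to another minimizer.}
Call $(g',\Si')$ \emph{$j$-admissible} if $g'$ is within $1/j$ of $g$, and $\Si'$ is a $g'$-minimizer within Hausdorff distance $R_j/j$ of $\Si$. For $(x,s)\in Q_j$ define
\begin{gather*}
U(x,s)=B_{2s}(x)\cap\{\dist(\cdot,J)>s/2\},\qquad \widehat U(x,s)=B_{4s}(x)\cap\{\dist(\cdot,J)>s/8\},\\
D(x,s)=\min\Big\{s,\ \sup_{z\in\Si\cap U(x,s)}\dist(z,\Si')\Big\}.
\end{gather*}
Suppose that $D(x_j,s_j)/s_j\to0$ along a sequence of $j$-admissible pairs. Then the rescalings of $\Si$ and of $\Si'$ have the same limit, by Lemma \ref{l.blowup}. By (M2) and (b), there is thus $\ve_0\in(0,1)$ such that the following hold whenever $(g',\Si')$ is $j$-admissible, $(x,R)\in Q_j$ and $D(x,R)\leq\ve_0R$.
\begin{itemize}
\item[(c)] The set $\sing\Si'$ is flat at $(x,R)$.
\item[(d)] The points of $\Si\cap\widehat U(x,R)$ are $(R/K)$-regular. Over this set $\Si'$ is the normal graph of a function $u$, whose scale-invariant $C^3$ norm is smaller than any constant fixed in advance.
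\end{itemize}
If in addition $\Si$ is $g'$-minimal in $\widehat U(x,R)$, then $u$ solves a homogeneous linear elliptic equation with scale-invariant bounds. The interior $L^2$--$L^\infty$ estimate and Lemma \ref{l.spring} then give
\begin{equation}\label{e.linear}
D(x,s)\leq K\exp(KR^{-1/4})\Big(\int_{\Si'}f\Big)^{1/2}\qquad\text{for }R/2\leq s\leq R.
\end{equation}

Now let $(x,s)\in Q_j$ be arbitrary, and suppose that $\Si$ is $g'$-minimal in $\widehat U(x,R)$ for all $R\in[s,R_j]$. We claim that
\begin{equation}\label{e.apriori}
D(x,s)\leq K\exp(Ks^{-1/4})\Big(\int_{\Si'}f\Big)^{1/2}.
\end{equation}
Indeed, $D(x,R_j)\leq R_j/j\leq\ve_0R_j$. Let $R$ be the smallest number of the form $2^{-k}R_j$ with $R\geq s$ and $D(x,R)\leq\ve_0R$. If $R<2s$, then \eqref{e.linear} applies directly. Otherwise $D(x,s)\leq s\leq R/2<D(x,R/2)/\ve_0$, and we apply \eqref{e.linear} to $D(x,R/2)$.

\smallskip\noindent\textbf{Step 3: The perturbation.}
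Choose rationals $\vartheta_j\to\theta$ with $1<\vartheta_j\leq\inf_{J_j}\Theta_\Si$. Apply property $(P)$ to $J_j$ and $\vartheta_j$ with $\delta=R_j/j$. We obtain an open neighborhood $\mathcal U_j$ of $g$, which we take to lie within $1/j$ of $g$. Fix $\mu_j\in(0,1]$ with $g_{1+\mu_jf}\in\mathcal U_j$.

Let $\rho_j<R_j/(100j)$ be a positive number, to be fixed in Step 4. By Lemma \ref{l.blowup}(i) there is $z_j\in\Si$ with $\dist(z_j,q_j)=\rho_j$ and $\dist(z_j,J)\geq0.9\rho_j$. For some fixed $c_0\in(0,1/20)$, the set $\Si\cap B_{2c_0\rho_j}(z_j)$ is a nearly flat disc with scale-invariant bounds. Let $\zeta_j$ be the signed distance to this disc. Let $b_j\geq0$ be a standard cut-off function, supported in $B_{c_0\rho_j}(z_j)$ and equal to $1$ on the ball of half the radius. Put
\[\omega_j=1+\mu_jf-t_j\rho_j^{-2}b_j\zeta_j,\qquad g_j=g_{\omega_j}.\]
By Lemma \ref{l.unique}, the $g_j$-minimizers converge to $\Si$ as $t_j\to0$. Once $\rho_j$ is fixed, we may therefore choose $t_j>0$ so small that $g_j\in\mathcal U_j$, and that every $g_j$-minimizer is $j$-admissible and smoothly close to $\Si$ near the disc. By the choice of $\mathcal U_j$, there are a $g_j$-minimizer $\Si_j$ and a continuum
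\[J_j'\subset\{\Theta_{\Si_j}\geq\vartheta_j\}\]
within Hausdorff distance $R_j/j$ of $J_j$. Let $D_j$ be the function $D$ associated with $\Si_j$.

Since $f$ and $df$ vanish on $\Si$, the $g_j$-mean curvature of $\Si$ is $-t_j\rho_j^{-2}b_j$. Thus the height of $\Si_j$ over the disc solves a linear elliptic equation with scale-invariant bounds and with this right-hand side. Testing the equation against $b_j$ gives
\begin{equation}\label{e.force}
t_j\leq KD_j(q_j,\rho_j).
\end{equation}
Next, $\int_{\Si_j}\omega_j\leq\int_\Si\omega_j=\cH^8(\Si)\leq\cH^8(\Si_j)$. Together with \eqref{e.force}, this yields
\begin{equation}\label{e.work}
\mu_j\int_{\Si_j}f\leq t_j\rho_j^{-2}\int_{\Si_j}b_j\zeta_j\leq K\rho_j^{6}D_j(q_j,\rho_j)^2.
\end{equation}

\smallskip\noindent\textbf{Step 4: The choice of scale.}
On $Q_j$ define
\[\delta_j(x)=1-\frac{\dist(x,q_j)}{R_j},\qquad \eta_j(x,s)=\exp\Big(-\frac1{\delta_j(x)+s/R_j}\Big),\qquad \Lambda_j=\sup_{Q_j}\frac{\eta_jD_j}{w}.\]
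We have $0<\Lambda_j<\infty$, by \eqref{e.force} and because $D_j(x,s)\leq s$. Lemma \ref{l.weight}(i) gives $D_j(q_j,\rho_j)\leq e\Lambda_j\rho_j^{-5/2}$. So \eqref{e.work} implies
\begin{equation}\label{e.energy}
\int_{\Si_j}f\leq K\mu_j^{-1}\rho_j\Lambda_j^2.
\end{equation}

Call $(x,s)\in Q_j$ \emph{coarse} if $s/R_j\geq\delta_j(x)^3/j$. The set $\widehat U(x,R)$ can meet $\spt b_j$ only if $R\leq9\rho_j$ and $\dist(x,q_j)\leq40\rho_j$. Since $\rho_j<R_j/(100j)$, this cannot happen when $(x,s)$ is coarse and $R\geq s$. Hence \eqref{e.apriori} holds at coarse pairs. At such pairs we also have $\eta_j\leq\exp(-\frac12(js/R_j)^{-1/3})$, which decays faster than $\exp(Ks^{-1/4})$ grows as $s\to0$. By \eqref{e.energy}, there is a constant $K_j$, independent of $\rho_j$ and $t_j$, such that
\[\frac{\eta_jD_j}{w}\leq K_j(\rho_j/\mu_j)^{1/2}\Lambda_j\qquad\text{at every coarse pair.}\]
We now fix $\rho_j$ so that $K_j(\rho_j/\mu_j)^{1/2}\leq1/4$.

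Choose $(x_j,s_j)\in Q_j$ at which $\eta_jD_j/w\geq\Lambda_j/2$, and put $\tau_j=D_j(x_j,s_j)\in(0,s_j]$. This pair is not coarse, that is,
\begin{equation}\label{e.fine}
s_j/R_j<\delta_j(x_j)^3/j.
\end{equation}
Since $\eta_j$ is increasing in $s$, Lemma \ref{l.weight}(i) gives
\begin{equation}\label{e.decay}
D_j(x_j,R)\leq2\tau_j(R/s_j)^{-3/2}\qquad\text{for }s_j\leq R\leq R_j.
\end{equation}
After passing to a subsequence, $\Si^{x_j,s_j}\to C\in\sC_\theta$ and $\Si_j^{x_j,s_j}\to S$.

\smallskip\noindent\textbf{Step 5: The two limits agree.}
By \eqref{e.decay} there is a constant $L$ such that $D_j(x_j,R)\leq\ve_0R$ for $Ls_j\leq R\leq R_j$. By (a) and (c), the continuum $J_j'$ crosses at $(x_j,1/j)$ and is flat at $(x_j,R)$ for $Ls_j\leq R\leq1/j$. Lemma \ref{l.cross} shows that $J_j'$ meets $\overline B_{4Ls_j}(x_j)$. Therefore $S$ has a point $v$ of density at least $\theta$. By Lemma \ref{l.blowup}(ii) and the monotonicity formula, $S$ is a cone with vertex $v$.

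Let $z\in C$ satisfy $|z|<2$ and $r(z)>1/2$. Passing to the limit in \eqref{e.decay}, we get $\dist(Rz,S)\leq2R^{-3/2}$ for all large $R$. Hence the cone $S-v$ contains every such $z$, and $S=C+v$ by Lemma \ref{l.blowup}(iii). But $\dist(Rz,C+v)\to|\langle v,\nu_C(z)\rangle|$ as $R\to\infty$. So $\langle v,\nu_C\rangle$ vanishes on an open set, and by analyticity on all of $\reg C$. Thus $S=C+v=C$.

\smallskip\noindent\textbf{Step 6: Linearization.}
By Step 5, $\tau_j/s_j\to0$. Moreover, over rescaled regions exhausting $\reg C$, the hypersurface $\Si_j$ is a normal graph over $\Si$. Let $u_j$ be its height divided by $\tau_j$.

Let $z\in\reg C$. By (b), there are $x_j'\in J$ whose rescalings converge to the projection of $z$ onto the axis. Put $s_j'=r(z)s_j$. By \eqref{e.fine}, we have $(x_j',s_j')\in Q_j$ for large $j$, and $\eta_j(x_j',s_j')/\eta_j(x_j,s_j)\to1$. The choice of $(x_j,s_j)$ and Lemma \ref{l.weight}(ii) give
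\[\limsup_{j\to\infty}D_j(x_j',s_j')/\tau_j\leq2\,r(z)^{\gamma(C)}.\]
In particular the functions $u_j$ are locally uniformly bounded.

In the rescaled variables, $u_j$ solves a linear elliptic equation whose coefficients converge locally smoothly to those of $L_C$. Its right-hand side is $\pm(t_j/\tau_j)(s_j/\rho_j)^2b_j$. After passing to a subsequence, there are two cases. In the first, the rescaled support of $b_j$ eventually leaves every compact subset of $\reg C$. In the second, $\rho_j$ is comparable to $s_j$ and $\dist(q_j,x_j)=O(s_j)$; then $t_j/\tau_j$ is bounded, by \eqref{e.force} and the bounds on $u_j$. In both cases a subsequence of $u_j$ converges locally smoothly to a function $u$ with $|u|\leq2r^{\gamma(C)}$, such that $L_Cu$ has compact support and one sign.

By (b), the rescaled sets $\Si\cap U(x_j,s_j)$ stay away from the axis. Hence $u\neq0$, by the definition of $\tau_j$. This contradicts Lemma \ref{l.liouville}.
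\end{proof}

\subsection{Proofs of Lemmas}\label{s.lemmas}

\begin{proof}[Proof of Lemma \ref{l.blowup}]
For a small fixed $r_0$, the area ratio of $\Si_j$ in $B_{r_0}(x_j)$ converges to that of $\Si$ in $B_{r_0}(q)$, and the latter tends to $\theta$ as $r_0\to0$. Almost monotonicity now gives (ii).

In particular, a limit $C$ of $\Si^{x_j,s_j}$ has density at most $\theta$ at infinity. By the choice of $q$, it has density at least $\theta$ at every accumulation point of the sets $J^{x_j,s_j}$. These points include $0$ and, since $J$ is connected, a point of the unit sphere. So $C$ is a cone about two distinct points, and therefore splits off a line. All the accumulation points are singular, so they lie on the axis. This proves (i).

For (iii), let $S$ be the boundary in question. The analytic hypersurface $\reg C\setminus\sing S$ is connected, so $C\subset S$ by unique continuation. By monotonicity, $\cH^8(S\cap B_R)\leq\cH^8(C\cap B_R)$ for all $R$. Hence $S=C$.
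\end{proof}

\begin{proof}[Proof of Lemma \ref{l.weight}]
For $x\in J$ and $k\geq0$, choose $C\in\sC_\theta$ closest to $\Si^{x,2^{-k}}$ in a fixed metric for local Hausdorff convergence, and put $\beta_k^0(x)=\gamma(C)$. For $2^{-k-1}<s\leq2^{-k}$ define
\[\beta(x,s)=\inf_{x'\in J}\big(\beta_k^0(x')+2^k\dist(x,x')\big),\qquad w(x,s)=\exp\Big(-\int_s^1\beta(x,\sigma)\frac{d\sigma}\sigma\Big).\]
Then $-5/2\leq\beta\leq-3/2$, which gives (i). Only points $x'$ within $2^{-k}$ of $x$ matter in the infimum, and $\beta(\cdot,s)$ is $(1/s)$-Lipschitz.

In the situation of (ii), the rescaled points of $J$ accumulate only on the axis of $C$, and $C$ is invariant under dilations about such points. Hence $\beta(x_j,\sigma s_j)$ and $\beta(x_j',\sigma s_j)$ both tend to $\gamma(C)$, for each $\sigma>0$. Their difference is at most a constant times $1/\sigma$. By dominated convergence, $w(x_j',s_j)/w(x_j,s_j)\to1$ and $w(x_j',\sigma s_j)/w(x_j',s_j)\to\sigma^{\gamma(C)}$.
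\end{proof}

\begin{proof}[Proof of Lemma \ref{l.spring}]
By the interior estimates for minimal graphs, there is $c>0$ such that $\dist(\cdot,\Si)^2$ is smooth in $B_{10cs}(z)$, with scale-invariant bounds on all derivatives, whenever $z$ is $s$-regular and $s$ is small. For $s=2^{-k}$ with $k$ large, multiply $\dist(\cdot,\Si)^2$ by a non-negative cut-off function at scale $s$, equal to $1$ within $2cs$ of the $s$-regular points and supported within $5cs$ of them. The resulting function $f_k$ satisfies $\|f_k\|_{C^m}\leq K_m2^{km}$ for every $m$. Let $f_*\geq0$ be any smooth function with zero set $\Si$. Then $f=f_*+\sum_k\exp(-2^{k/4})f_k$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.cross}]
Take a continuum in $Z^{x,R}\cap\overline B_1$ of diameter at least $3/2$. Its projection onto the line is a subinterval of $[-1,1]$ of length at least $1.48$, so it contains $[-0.24,0.24]$. By $(*)$, some subcontinuum projects onto $[-0.24,0.24]$. This subcontinuum lies in $\overline B_{1/4}$ and has diameter greater than $3/8$.
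\end{proof}

\section{Smoothing}\label{s.smoothing}

In this section we prove the following.

\begin{pro}\label{p.smoothing}
Suppose that $\Si$ is the only $g$-minimizer and that $\sing\Si$ is totally disconnected. Then every neighborhood of $g$ contains a metric which has a smooth minimizer.
\end{pro}

We use this result of Chodosh--Mantoulidis--Schulze--Wang.

\begin{thm}[{\cite[Theorem 1.4 and Corollary 1.6]{cmsw}}]\label{t.cmsw}
Let $N$ be a Riemannian manifold without boundary, $8\leq\dim N\leq11$. Let $\mathscr F$ be a family of minimizing boundaries in $N$ with pairwise disjoint supports, whose singular sets lie in a common compact set. Let $\mathfrak T$ be a Lipschitz function on the union of the supports which is constant on each of them. Then, for almost every $t$, every member of $\mathscr F$ on which $\mathfrak T=t$ is smooth.
\end{thm}

We may assume that $\sing\Si\neq\emptyset$. Let $\Lambda$ be a large constant depending only on $g$, to be fixed in Lemma \ref{l.ae}. Since $\sing\Si$ is compact and totally disconnected, it lies in a smooth open set $N$ whose components have diameter at most $1/\Lambda$ and whose boundary is transverse to $\Si$. In some neighborhood $N'$ of $\overline N$ we can write $\Si=\partial E$. Put
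\[Y=\Si\cap\partial N,\qquad\Si^{\inn}=\Si\cap\overline N,\qquad\Si^{\out}=\Si\setminus N.\]

Fix a collar $Y\times[-3,3]\subset N'\cap\reg\Si$ of $Y$, and write $W_i=Y\times[-i,i]$. On a thin tube over $W_3$ we use Fermi coordinates $(x,z)$, with $E=\{z<0\}$. After adjusting $N$, we may assume that in this tube $\partial N=\{x\in Y\}$. For small $d\in C^\infty(Y)$, let $Y_d\subset\partial N$ be the graph of $d$. Extend $d$ to be constant in the collar direction, and let $\Phi_d(x,z)=(x,z+\chi_0(x,z)d(x))$, where $\chi_0\geq0$ is a fixed cut-off function equal to $1$ near $Y$. Then $\Phi_e(Y_d)=Y_{d+e}$ for small $d$ and $e$.

An \emph{inner solution} for $d$ is a chain of least mass among those which differ from $\Phi_d(\Si^{\inn})$ by a boundary. \emph{Outer solutions} are defined in the same way using $\Si^{\out}$. Let $\cI(d)$ be the sum of the two least masses. The sum of an inner and an outer solution is a cycle in $\alpha$. Since $\Si$ is the only minimizer, $\Si^{\inn}$ and $\Si^{\out}$ are the only solutions for $d=0$, and $\cI(d)>\cI(0)$ for $d\neq0$.

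Let $X\subset C^\infty(Y)$ be a finite-dimensional subspace containing the constants. As $d\to0$ in $X$, the inner and outer solutions converge to $\Si^{\inn}$ and $\Si^{\out}$, as measures and in the Hausdorff distance. By Allard's interior and boundary regularity theorems \cite{all,all2} and Schauder theory, the convergence is smooth away from $\sing\Si$, up to the boundary. We fix a small closed ball $\cB\subset X$ about $0$. For $d\in\cB$ the outer solutions are then smooth. The inner solutions lie in $N\cup Y_d$, and near $Y$ they are graphs of small slope.

\begin{lem}\label{l.ae}
Almost every $d\in\cB$ has a smooth inner solution.
\end{lem}

\begin{proof}
An inner solution differs from $\Phi_d(\Si^{\inn})$ by the boundary of a set of small volume. This boundary lies in $\overline N$, and hence so does the set. Thus the inner solutions correspond to the sets $F\subset N'$ which minimize the perimeter $P$ in $N'$ subject to $F=\Phi_d(E)$ outside $N$. Let $F$, $F'$ be such minimizers for data $d\leq d'$. The inequality
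\[P(F\cap F')+P(F\cup F')\leq P(F)+P(F')\]
(see \cite[Lemma 12.22]{mag}) shows that $F\cap F'$ is a minimizer for $d$ and that $F\cup F'$ is one for $d'$. So the minimizer $F_d$ of largest volume contains all the others, and $F_d\subset F_{d'}$ whenever $d\leq d'$.

Fix $d$. For constants $t$ with $d+t\in\cB$, let $S_t$ be the inner solution given by $F_{d+t}$. Let $t<t'$. By Simon's strict maximum principle \cite{sim2}, a component of $S_t\cap N$ and a component of $S_{t'}\cap N$ are either disjoint or equal. A common component would be compact, because $Y_{d+t}\cap Y_{d+t'}=\emptyset$. This is impossible in a small ball, so $S_t\cap S_{t'}=\emptyset$.

We claim that $\dist(S_t,S_{t'})\geq(t'-t)/4$. It suffices to work in the closure of one component $N_0$ of $N$. We use a two-point argument like that of Ilmanen \cite{ilm}. Fix $p\in N_0$ and put $\psi=1+\Lambda\dist(\cdot,p)^2$. On $\overline N_0$ we have $1\leq\psi\leq2$, $|\nabla\psi|\leq2$ and $\nabla^2\psi\geq\Lambda g$. Let $m\in(0,1/\Lambda]$ be the minimum of $\dist(x,x')/\psi(x)$ over $x\in S_t\cap\overline N_0$ and $x'\in S_{t'}\cap\overline N_0$.

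Suppose that it is attained with $x,x'\in N_0$. Then $S_{t'}$ avoids the open ball of radius $\dist(x,x')$ about $x$. Likewise $S_t$ avoids the set $\{\dist(\cdot,x')<m\psi\}$, whose boundary is smooth near $x$. So the tangent cones at $x$ and $x'$ lie in half-spaces, and both points are regular. The function $\dist(x,x')-m\psi(x)$ on $S_t\times S_{t'}$ has a local minimum at this pair. Its first derivatives vanish, so the two tangent planes have orthonormal bases $e_i$ and $e_i'$ with $|e_i-\Pi e_i'|\leq Km$. Here $\Pi$ is parallel transport and $K$ depends only on $g$. The second variation of length gives
\[\nabla^2\dist\big((e_i,e_i'),(e_i,e_i')\big)\leq\frac{|e_i-\Pi e_i'|^2}{\dist(x,x')}+K\dist(x,x')\leq K'm,\]
where $K'$ depends only on $g$. We sum the second derivatives of our function in the directions $(e_i,e_i')$. The second fundamental forms drop out, since both hypersurfaces are minimal, and we obtain $0\leq8m(K'-\Lambda)$. Fixing $\Lambda>K'$, we reach a contradiction.

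So the minimum is attained with $x\in Y_{d+t}$ or $x'\in Y_{d+t'}$. Since both solutions are graphs of small slope near $Y$, we then have $\dist(x,x')\geq(t'-t)/2$. The claim follows.

The function equal to $t$ on $S_t$ is therefore Lipschitz. By Theorem \ref{t.cmsw}, applied in each component of $N$, almost every $S_t$ is smooth. The set of $d\in\cB$ having a smooth inner solution is Borel, since for each $k$ those having one with $|A|\leq k$ form a closed set. Fubini's theorem completes the proof.
\end{proof}

The next lemma is a form of Jensen's lemma \cite[Lemma A.3]{cil}.

\begin{lem}\label{l.contact}
There are $d_j\to0$ in $X$ and linear functions $\ell_j$ on $X$ such that $d_j$ has a smooth inner solution and
\begin{equation}\label{e.contact}
\cI(d)\geq\cI(d_j)+\ell_j(d-d_j)\qquad\text{for all }d\in\cB.
\end{equation}
\end{lem}

\begin{proof}
Applying $\Phi_e$ to the solutions for $d$ bounds $\cI(d+e)$ from above by a smooth function of $e$. This function has uniformly bounded first and second derivatives, and equals $\cI(d)$ at $e=0$. So $\cI$ is Lipschitz and semiconcave.

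Let $Z_\delta$ be the set of points where $\cI-\ell$ attains its minimum over $\cB$, for some linear $\ell$ with $|\ell|\leq\delta$. Since $0$ is the only minimum of $\cI$, the compact sets $Z_\delta$ shrink to $\{0\}$ as $\delta\to0$. For small $\delta$, semiconcavity implies that $\cI$ is differentiable at the points of $Z_\delta$, and that $D\cI$ is Lipschitz on $Z_\delta$. The image of $D\cI|_{Z_\delta}$ is the ball $\{|\ell|\leq\delta\}$, so $Z_\delta$ has positive measure. Now apply Lemma \ref{l.ae}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.smoothing}]
Fix $\mu\in(0,1]$, and let $\ve_1\in(0,1)$ be a number to be chosen in terms of $\mu$. By the Arzel\`a--Ascoli theorem, we can choose $X$ so that every $\vp\in C^2(Y)$ lies within $\ve_1\|\vp\|_{C^2}$ of $X$ in the $C^1$ norm. Below, $K$ denotes constants independent of $\mu$, $\ve_1$, $X$ and $j$, and $j$ is large depending on $X$.

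\smallskip\noindent\textbf{Part 1: The hypersurface and the metric.}
Let $d_j$ be as in Lemma \ref{l.contact}, and let $S_j$ be the sum of a smooth inner solution and an outer solution for $d_j$. It is smooth except for a crease along $Y_{d_j}$. Over $W_3$ it is the graph of a Lipschitz function $u_j$, which tends to $0$ smoothly on each side of $Y$. Let $\chi$ be a cut-off function supported in the interior of $W_1$ and equal to $1$ near $Y$. Replacing $u_j$ by $v_j=(1-\chi)u_j$, we obtain a smooth closed embedded hypersurface $\Si_j\in\alpha$. Its mean curvature is supported over the interior of $W_1$ and tends to $0$ smoothly.

Let $\xi\geq0$ be a cut-off function supported in the tube and equal to $1$ near $W_2$. Put
\[f_j=\xi\,a_j(x)\,(z-v_j(x)),\qquad\omega_j=1+f_j+\mu\,\xi\,(z-v_j(x))^2,\]
where $a_j$ is chosen so that the normal derivative of $f_j$ along $\Si_j$ cancels its mean curvature. Then $a_j$ is supported in the interior of $W_1$ and tends to $0$ smoothly, and $\Si_j$ is minimal for $g_j=g_{\omega_j}$. The metrics $g_j$ converge to $g_{1+\mu\xi z^2}$, which tends to $g$ as $\mu\to0$. It remains to show that $\Si_j$ is a $g_j$-minimizer.

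\smallskip\noindent\textbf{Part 2: Minimality.}
Let $T_j$ be a $g_j$-minimizer. The only minimizer of the limit metric is $\Si$, so $T_j\to\Si$. Over $W_2$ we can therefore write $T_j$ as the graph of $v_j+\vp_j$, with $\vp_j\to0$ smoothly. Both $T_j$ and $\Si_j$ are $g_j$-minimal. So $\vp_j$ solves a homogeneous linear elliptic equation, whose coefficients converge to those of the Jacobi operator of $\Si$ minus $2\mu$. Hence
\[\|\vp_j\|_{C^2(W_1)}\leq K\sigma_j,\qquad\text{where }\sigma_j=\|\vp_j\|_{L^2(W_2)}.\]
Write $\vp_j|_Y=e_j+e_j'$, with $e_j\in X$ and $\|e_j'\|_{C^1}\leq K\ve_1\sigma_j$. Put $\vp_j'=\vp_j-\chi e_j'$.

For a Lipschitz function $u$ on $W_1$, let $\cA(u)$ be the $g$-area of its graph, and let $\cA_j(u)$ be its area with weight $1+f_j$. Let $\mathcal Q$ be the quadratic term in the Taylor expansion of $\cA$ at $0$. The function $v_j$ solves the Euler--Lagrange equation of $\cA_j$, while $u_j$ solves that of $\cA$ away from $Y$. Therefore
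\begin{align}
\cA_j(v_j+\vp_j)-\cA_j(v_j)&=\beta_j+\mathcal Q(\vp_j)+o(\sigma_j^2),\label{e.t1}\\
\cA(u_j+\vp_j')-\cA(u_j)&=\beta_j+\int_Y\kappa_je_j+\mathcal Q(\vp_j')+o(\sigma_j^2).\label{e.t2}
\end{align}
Here $\int_Y\kappa_je_j$ is the first variation along the crease. The boundary term $\beta_j$ on $\partial W_1$ is the same in both lines, because $u_j=v_j$, $\vp_j=\vp_j'$ and $f_j=0$ near $\partial W_1$. By \eqref{e.contact}, the function $e\mapsto\bM(\Phi_e(S_j))-\ell_j(e)$ has a local minimum at $e=0$. Hence $\int_Y\kappa_je=\ell_j(e)$ for all $e\in X$.

Remove the graphs over $W_1$ from $T_j$ and from $S_j$, and let $m_j$ be the $g$-area of the first remainder minus that of the second. In $T_j$, replace the graph of $v_j+\vp_j$ over $W_1$ by that of $u_j+\vp_j'$. The resulting cycle meets $\partial N$ along $Y_{d_j+e_j}$, and $d_j+e_j\in\cB$. Its two parts are close to $\Si^{\inn}$ and $\Si^{\out}$ in the flat norm, so they are competitors in the inner and outer problems. Thus \eqref{e.contact} gives
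\[m_j+\cA(u_j+\vp_j')-\cA(u_j)\geq\cI(d_j+e_j)-\cI(d_j)\geq\ell_j(e_j).\]
By \eqref{e.t2}, this means that $m_j+\beta_j\geq-\mathcal Q(\vp_j')-o(\sigma_j^2)$. Using \eqref{e.t1}, we conclude that
\begin{align*}
\bM_{g_j}(T_j)-\bM_{g_j}(\Si_j)&\geq m_j+\cA_j(v_j+\vp_j)-\cA_j(v_j)+\tfrac\mu2\sigma_j^2\\
&\geq\mathcal Q(\vp_j)-\mathcal Q(\vp_j')+\big(\tfrac\mu2-o(1)\big)\sigma_j^2\\
&\geq\big(\tfrac\mu2-K\ve_1-o(1)\big)\sigma_j^2.
\end{align*}
Choose $\ve_1<\mu/(4K)$. The right-hand side is then non-negative for large $j$, so $\Si_j$ is a $g_j$-minimizer.
\end{proof}

\section{Proof of the main theorem}

Let $\cG_{\mathrm{reg}}\subset\cG$ be the set of metrics all of whose minimizers are smooth.

To see that $\cG_{\mathrm{reg}}$ is open, let $g_j\to g\in\cG_{\mathrm{reg}}$ and let $\Si_j$ be $g_j$-minimizers. By (M2), every subsequence has a further subsequence converging to a $g$-minimizer. This limit is smooth, so the convergence is smooth everywhere. Hence $\Si_j$ is smooth for large $j$.

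To see that $\cG_{\mathrm{reg}}$ is dense, let $\mathcal U\subset\cG$ be open and non-empty. By Lemma \ref{l.residual} and Proposition \ref{p.disconnected}, some metric in $\mathcal U$ has a minimizer $\Si$ with totally disconnected singular set. By Lemma \ref{l.unique}, $\Si$ is the only minimizer of some metric in $\mathcal U$. By Proposition \ref{p.smoothing}, some metric in $\mathcal U$ has a smooth minimizer. A second application of Lemma \ref{l.unique} makes this minimizer unique without leaving $\mathcal U$. Thus $\mathcal U$ meets $\cG_{\mathrm{reg}}$, and Theorem \ref{t.main} is proved.\qed

\end{document}
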